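\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\subg}[1]{\langle #1\rangle}

\title{Zilber's Dichotomy and Lascar Rank in the Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a type of Lascar rank one in the theory of the free group is either trivial or non-orthogonal to a centralizer, and that every countable ordinal is the Lascar rank of a type.
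\end{abstract}

\section{Introduction}

The common theory of the non-abelian free groups \cite{Sela6,KM06} is stable \cite{Sela8} but not superstable \cite{Poizat}, so the ranks attached to forking take ordinal values on only a part of it. Perin and Sklinos \cite{PS} showed that a formula of ordinal Shelah rank acquires no new solutions in larger free groups. De la Nuez Gonz\'alez, Perin and Sklinos \cite{NPS} then bounded from below the Shelah rank of hyperbolic tower varieties. The geometric analysis of ranked sets starts from the types of rank one. About these little was known beyond the example of centralizers, which are pure abelian groups by a theorem of Byron and Sklinos \cite{BS}.

Here we determine which geometries occur in rank one. We prove that a minimal type, in any imaginary sort and over any parameters, is either trivial or non-orthogonal to a centralizer (Theorem \ref{Dichotomy}). In particular every type of finite Lascar rank is one-based. The closest earlier results say that the theory is $n$-ample for all $n$ \cite{OT,SkAmple} and that it interprets no infinite field \cite{BS,SkFields}. They left open whether the free group contains a counterexample to Zilber's trichotomy, such as those of \cite{Hr93}. Our theorem shows that it does not.

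We also show that the trivial alternative occurs, and that Lascar rank reaches well beyond the superstable part. For every countable ordinal $\alpha\geq1$ we construct a type of Lascar rank $\alpha$ none of whose formulas has ordinal Shelah rank (Theorem \ref{Ranks}). Every formula in such a type acquires new solutions in a larger free group, so the theorem of \cite{PS} has no analogue for Lascar rank. The converse conjectured in \cite{PS} concerns formulas, and we do not address it.

The proof of the dichotomy uses Sela's envelopes \cite{Sela9} to approximate a minimal type by families of words with one periodic parameter. In the limit, the algebraic closure of independent realizations becomes an amalgamated product. We finish with Hrushovski's theorem on unimodular types \cite{Hr92} and a form of the non-commutativity argument of Sklinos \cite{SkFields}. The types of Theorem \ref{Ranks} describe infinitely decomposable words, in the spirit of the minimal types of separably closed fields \cite{CW}.

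\section{Lascar rank}

\subsection{Definitions and general facts}

Fix a non-abelian free group $\F$ of finite rank and two distinct basis elements $f_1,f_2$. We name the elements of $\F$ by constants and work in a monster model $\M\succ\F$. A \textbf{model} is a small elementary submodel of $\M$. Elements of $\M$ are called real, and $\acl$ and $\dcl$ denote the real parts of $\acl^{eq}$ and $\dcl^{eq}$. We write $|b|$ for the largest word length of an entry of a tuple $b$ in $\F$. Our reference for stability is \cite{Pillay}.

\begin{definition}
The \textbf{Lascar rank} $U$ is the foundation rank of complete types under forking extension. A stationary type of Lascar rank one is \textbf{minimal}. It is \textbf{trivial} if, over any base, pairwise independent realizations of its non-forking extension are independent. It is \textbf{locally modular} if algebraic closure on its realizations becomes a modular pregeometry once a realization is named.
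\end{definition}

The Lascar rank of a type is at most the Shelah rank of any of its formulas. A minimal type has exactly one non-algebraic extension to each larger set. Triviality and local modularity are preserved by non-orthogonality, and trivial types are locally modular.

\begin{fact}\label{Geometric}
Let $p$ be a minimal type over a model $M$.
\begin{enumerate}
\item \textup{\cite{Buechler}} If $p$ contains a formula of Shelah rank one but none of Morley rank one, then $p$ is locally modular.
\item \textup{\cite{Hr92}, \cite[Sections 2.4 and 5.3]{Pillay}} Suppose that $p$ is unimodular: whenever $a$ and $b$ are tuples of independent realizations, interalgebraic over $M$, the multiplicities of $a$ over $Mb$ and of $b$ over $Ma$ agree. Then $p$ is locally modular.
\item \textup{\cite{Hr87}} If $p$ is locally modular and not trivial, it is non-orthogonal to the generic type of a connected abelian group of Lascar rank one, type-definable in $\M^{eq}$.
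\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Section 1.4]{Pillay}}]\label{Domination}
Let $M$ be an $\aleph_1$-saturated model and let $b\in\M^{eq}$. There is a model $M'\supseteq M$ with $b\in M'^{eq}$ such that every set independent from $b$ over $M$ is independent from $M'$ over $M$.
\end{fact}

\subsection{Passing from $\F$ to other models}

Sklinos proved that the free group does not have the finite cover property (\cite{SkFCP}, with a correction in \cite{SkFields}). We use this in two forms.

\begin{fact}\label{NFCP}
For every formula $\theta(x,y)$, in real or imaginary variables, there is $N$ with the following properties. An instance of $\theta$ with more than $N$ solutions has infinitely many. If finitely many instances of $\theta$ cover the sort of $x$, then at most $N$ of them already do.
\end{fact}

Thus a statement such as ``every map in this definable family is finite-to-one'' holds in $\M$ as soon as it holds in $\F$.

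\subsection{Centralizers and imaginaries}

A \textbf{centralizer} is the centralizer $C(c)$ in $\M$ of an element $c\neq1$. The group $\M$ is torsion-free, and its centralizers are abelian and malnormal.

\begin{lemma}\label{Centralizers}
A centralizer has Shelah rank one, and none of its infinite definable subsets has ordinal Morley rank. Its non-algebraic types over models are generic, minimal and locally modular.
\end{lemma}

\begin{proof}
In $\F$ the structure induced on a centralizer is that of $(\Z,+)$ \cite[Corollary 6.28]{BS}. So finitely many translates of any infinite definable subset cover it. By Fact \ref{NFCP} this remains true in $\M$, which gives rank one and genericity. The subgroups of $2^n$-th powers form an infinite descending chain, which excludes Morley rank. Now apply Fact \ref{Geometric}(1).
\end{proof}

A type is \textbf{orthogonal to centralizers} if it is orthogonal to every type that concentrates on a centralizer. If $\tp(b/M)$ has this property, then $b$ is independent over $M$ from every tuple in the union of the groups $C(c)$ with $c\in M\setminus\{1\}$.

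\begin{lemma}\label{Malnormal}
Let $H$ be a subgroup containing a model $M$, and suppose that $H\cap C(c)\subseteq M$ for all $c\in M\setminus\{1\}$. Then $M$ is malnormal in $H$. This applies to $H=\acl(Mb)$ when $\tp(b/M)$ is orthogonal to centralizers.
\end{lemma}

\begin{proof}
If $h\in H$ conjugates $c\in M\setminus\{1\}$ to $c'\in M$, so does some $m\in M$. Then $m^{-1}h\in H\cap C(c)$.
\end{proof}

For $g\neq1$ let $[g]$ be the conjugacy class of $C(g)$, and let $\LL$ be the imaginary sort of these classes. We shall see that no other imaginaries are needed.

By Sela's weak elimination of imaginaries \cite[Theorem 4.4]{Sela9}, every imaginary is interalgebraic with a tuple of \textbf{basic} imaginaries. Their corrected list is in \cite[Section 3.1]{SkFields}. It consists of tuples, cosets and double cosets of powers of centralizers, bilateral translates, and tuples of such objects and of centralizers up to simultaneous conjugation.

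We only need the following common feature of the list, once trivial classes are discarded. A basic imaginary is represented by a tuple consisting of non-trivial \emph{marked} entries and of \emph{linking} entries. Each linking entry $g$ is attached to a pair $(b,b')$ of marked entries, possibly equal. If a second tuple, written with tildes, represents the same imaginary, then there is $h$ such that
\[
C(b)=hC(\tilde b)h^{-1}\quad\text{and}\quad g\in C(b)\,h\tilde gh^{-1}\,C(b')
\]
for all marked entries $b$ and all linking entries $g$. Moreover, either one can always take $h=1$, or the class of a tuple is invariant under simultaneous conjugation.

\begin{lemma}\label{ReductionToL}
Let $M$ be a model and let $e\in\M^{eq}\setminus M^{eq}$. If $\tp(e/M)$ is orthogonal to centralizers, then $\acl^{eq}(Me)$ contains an element of $\LL$ outside $M^{eq}$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $e$ is basic. Call the simultaneous conjugacy class of $(C(b),C(b'))$ the \emph{position} of $(b,b')$.

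We first show that a position $\rho\in\acl^{eq}(Me)$ lies in $M^{eq}$. The classes $[b]$ and $[b']$ lie in $M^{eq}$, so $\rho$ is the position of a pair $(c,gc'g^{-1})$ with $c,c'\in M$. Given $c$ and $c'$, this pair is unique up to conjugation. If its entries commute, $\rho$ is the position of $(c,c)$. Otherwise $[c^2gc'^2g^{-1}]$ is definable over $M\rho$, so it lies in $M^{eq}$. It remains to see that this class determines $\rho$ up to finitely many choices, and we may check this in $\F$. There $c^2gc'^2g^{-1}$ is not a proper power \cite{LS}, so the class determines its translation length in the Cayley tree. That length bounds the distance between the axes of $c$ and $gc'g^{-1}$, which leaves finitely many double cosets $C(c)gC(c')$.

Let $B$ be generated by $M$ and all $C(c)$ with $c\in M\setminus\{1\}$. Say that $b\neq1$ is \emph{anchored} if $C(b)$ is conjugate to such a $C(c)$ by an element of $B$. By the argument of Lemma \ref{Malnormal}, an element conjugating the centralizer of one anchored element to that of another lies in $B$. Hence, if $b$ is anchored and the position of $(b,b')$ lies in $M^{eq}$, then $b'$ is anchored.

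Choose a representative of $e$ with an anchored marked entry. If its class is invariant under conjugation, we can do so by conjugating. Otherwise we add $f_1$ as a marked entry. Now $e$ determines the position of each pair of marked entries, and the position of $(b,gb'g^{-1})$ for each linking entry $g$. So all marked entries are anchored, and all entries lie in $B$. Thus $e\in\dcl^{eq}(B)$, and orthogonality gives $e\in M^{eq}$, a contradiction.
\end{proof}

\section{Towers and envelopes}

This section collects the remaining results of Sela that we use, and states our theorems.

\subsection{Floors and twists}

\begin{definition}
A group $T$ with a retraction $r$ onto a subgroup $T'\geq\F$ is a \textbf{floor} over $T'$ in each of the following cases.
\begin{itemize}
\item Free floor: $T=T'*\subg{t}$.
\item Abelian floor: $T=T'*_A(A\times\subg{t})$, where $A$ is the centralizer in $T'$ of an element $c\neq1$, the \textbf{peg}.
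\item Surface floor: $T$ splits with one surface vertex $\pi_1(\Sigma)$, glued along its boundary to vertex groups $H_1\geq\F,H_2,\dots,H_m$ whose free product is $T'$. The group $r(\pi_1(\Sigma))$ is non-abelian, and $\Sigma$ is a punctured torus or has $\chi(\Sigma)\leq-2$. We also allow $T=T'*\pi_1(\Sigma)$ with $\Sigma$ closed.
\end{itemize}
We call the $H_i$ the \textbf{lower groups}. In the cases where none were named, the only lower group is $H_1=T'$. A \textbf{tower} is obtained from $\F$ by adding finitely many floors.
\end{definition}

A \textbf{twist} by $c$ is one of the following automorphisms of $T$, each fixing $H_1$. For a free floor it is $t\mapsto tc$, with any $c\in\F\setminus\{1\}$. For an abelian floor it is $t\mapsto tc$, with $c$ the peg. For a surface floor it is the Dehn twist along a two-sided simple closed curve $c$ which is not peripheral and bounds no disc or M\"obius band. In this last case $\subg{c}$ is its own centralizer in $T$.

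\subsection{Envelopes}

All morphisms from a tower to $\F$ are the identity on $\F$. Certain sequences of such morphisms are called \textbf{test sequences} \cite{Sela2}. We only use the following properties.

\begin{fact}\label{Test}
Let $(h_n)$ be a test sequence of a tower $T$ whose top floor lies over $T'$.
\begin{enumerate}
\item Every non-trivial element of $T$ has non-trivial image for $n$ large.
\item Some test sequence of $T'$ agrees with $(h_n)$ on $H_1$, and up to conjugation on each of the other lower groups.
\item Let $\tau$ be a twist of the top floor, and suppose that $\F\models\phi(h_n(u))$ for all $n$. There are $m\geq1$ and a subsequence such that, for each $k\in m\Z$, we have $\F\models\phi(h_n\tau^k(u))$ for all large $n$ in the subsequence.
\end{enumerate}
\end{fact}

The first two properties come with the construction. The third is Sela's ``three levels of towers'' theorem; see \cite[Section 6.2]{SkFields}, and also \cite{BS} and \cite[Section 3.3]{NPS}. It says that whether a test sequence eventually satisfies $\phi$ depends only on which of finitely many closures of $T$ it extends to. These are congruence conditions on the exponents assigned to the abelian floors. The sequence $(h_n\tau^k)$ is again a test sequence, and it satisfies the same congruences when $k$ is divisible enough.

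A \textbf{subword} of a tuple $b$ in $\F$ is a single letter, or a subword of the reduced form of an entry of $b$ or of its inverse. Each floor has standard generators over the tower below: the letter $t$, or the generators of the surface group and the stable letters.

\begin{definition}
Let $u$ be a tuple in a tower $T$. The pair $(T,u)$ has \textbf{size at most $K$ over $b$} if:
\begin{itemize}
\item there are at most $K$ standard generators in all;
\item the entries of $u$, the pegs, the elements to which surfaces are glued, and the images of standard generators under the retractions are products of at most $K$ standard generators, their inverses, and subwords of $b$;
\item each standard generator is a product of at most $K$ elements of the lower groups of any higher floor.
\end{itemize}
\end{definition}

\begin{fact}[Sela]\label{Envelope}
For every formula $\phi(x,y)$ in real variables there is $K$ such that, for every $b$ in $\F$, there are finitely many triples $(T,u,(h_n))$ with the following properties.
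\begin{enumerate}
\item $T$ is a tower, $(h_n)$ is a test sequence of $T$, and $\F\models\phi(h_n(u),b)$ for all $n$.
\item Every solution of $\phi(x,b)$ in $\F$ is $h(u)$ for one of the triples and some morphism $h:T\to\F$.
\item Each pair $(T,u)$ has size at most $K$ over $b$.
\end{enumerate}
\end{fact}

This combines two results. Theorem 1.5 of \cite{Sela9} attaches to $\phi$ finitely many graded completions, each ending in a limit group that is rigid or solid relative to $y$. Every solution of $\phi(x,b)$ extends to one of the finitely many fibres over $b$ that carry a test sequence of solutions. Such a fibre is described by a tower. It is obtained from one of finitely many presentations by giving the generators of the terminal group their values under a rigid morphism, or under a shortest morphism in a strictly solid family.

By \cite[Theorems 1.2 and 1.7]{Sela3}, the segment spanned in the Cayley tree by each of these values is covered by boundedly many edges and translates of the segments spanned by the entries of $b$. So the values are products of boundedly many subwords of $b$, which gives (3).

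\subsection{Statement of the main results}

\begin{theorem}\label{Dichotomy}
Every minimal type in $\M^{eq}$ is either trivial or non-orthogonal to a generic type of a centralizer. In particular, every minimal type is locally modular.
\end{theorem}

\begin{corollary}\label{OneBased}
Every type of finite Lascar rank in $\M^{eq}$ is one-based, and hence so is every interpretable set of finite Shelah rank. No infinite interpretable set has ordinal Morley rank.
\end{corollary}

\begin{theorem}\label{Ranks}
For every countable ordinal $\alpha\geq1$ there is a type $p_\alpha\in S_1(\F)$ with $U(p_\alpha)=\alpha$. Every formula of $p_\alpha$ has Shelah rank $\infty$ and has a solution in $(\F*\Z)\setminus\F$. The minimal type $p_1$ is trivial.
\end{theorem}

\section{Curves in definable sets}

Let $c\neq1$ be an element of a model or of a tower. A \textbf{$c$-word} over that group is an expression
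\[
W(z)=g_0z^{k_1}g_1\cdots z^{k_l}g_l,\qquad k_i\in\Z\setminus\{0\},
\]
with coefficients $g_i$ in the group, in which $z$ ranges over the centralizer of $c$. Its \textbf{degree} is $\sum|k_i|$, and its \textbf{separators} are $g_1,\dots,g_{l-1}$. It is \textbf{reduced} if no separator commutes with $c$, and \textbf{constant} if $l=0$. A reduced word is \textbf{cyclically reduced} if $l\geq1$ and $g_lg_0$ does not commute with $c$.

\begin{lemma}\label{Words}
Let $W$ be a non-constant reduced $c$-word over a model $M$. Then $z\mapsto W(z)$ is finite-to-one on $C(c)$, so $W(z)\notin M$ whenever $z\notin M$. If $W$ is cyclically reduced, then $z\mapsto[W(z)]$ is finite-to-one, and $[W(z)]\notin M^{eq}$ whenever $z\notin M$.
\end{lemma}

\begin{proof}
By Fact \ref{NFCP} we may work in $\F$. Let $d$ generate the centralizer of $c$. The path spelled by $W(d^n)$ follows $l$ translates of the axis of $d$. Consecutive translates are distinct, so their overlap is bounded independently of $n$. For $|n|$ large, the reduced form of $W(d^n)$ therefore consists of $l$ maximal periodic \textbf{runs}, of lengths proportional to $|k_in|$ up to a bounded error, and of parts of bounded length. Its length tends to infinity with $|n|$.

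If $W$ is cyclically reduced, the axis of $W(d^n)$ is a bi-infinite sequence of such runs. A root of $W(d^n)$ shifts this sequence, so its translation length also tends to infinity.
\end{proof}

\begin{definition}
A \textbf{curve} in a definable set $X$ of real tuples is a tuple $W$ of reduced $c$-words, not all constant, such that $W(z)\in X$ for infinitely many $z\in C(c)$. A curve in $X\subseteq\LL$ is a cyclically reduced $c$-word $W$ such that $[W(z)]\in X$ for infinitely many $z\in C(c)$.
\end{definition}

By Lemma \ref{Words}, a set that contains a curve is infinite.

\begin{proposition}\label{Alternative}
Let $\phi(x,y)$ be a formula in which $y$ is real, and $x$ is a real tuple or a variable of sort $\LL$. There is $K$ such that, for every $b$ in $\F$, one of the following holds.
\begin{enumerate}
\item[(a)] The set $\phi(\F,b)$ is finite, and each of its points has a representative whose entries are products of at most $K$ subwords of $b$.
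\item[(b)] The set $\phi(\F,b)$ contains a curve over $\F$ whose words have degree at most $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify a subset of $\LL$ with its preimage in $\F\setminus\{1\}$, and let $(T,u,(h_n))$ be a triple from Fact \ref{Envelope}. Below, ``bounded'' means bounded in terms of $\phi$ alone.

We say that $u$ \emph{descends} to $u'$ in $T'$ in the following situations. In the case of tuples, $u$ lies in $H_1$, and $u'=r(u)=u$. In the case of $\LL$, either $u$ is conjugate into a lower group and $u'=r(u)$, or the top floor is abelian, $u$ is conjugate into $A\times\subg{t}$, and $u'$ is the peg. In the case of $\LL$ the element $u'$ is thus non-trivial and commutes with a conjugate of $u$. The pair $(T',u')$ has bounded size over $b$. By Fact \ref{Test}(1) and (2), the images of $u'$ under some test sequence of $T'$ satisfy $\phi(x,b)$.

Suppose that, for each triple, $u$ descends step by step to some $u_0$ in $\F$. The entries of $u_0$ are bounded products of subwords of $b$. Every solution of the form $h(u)$ equals $u_0$, or has the same class in $\LL$. So (a) holds.

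Otherwise we may assume that $u$ does not descend. In the case of $\LL$ we are free to conjugate $u$. We claim that there is a twist $\tau$, by an element $c$, such that
\[
\tau^k(u)=W(c^k)\qquad(k\in\Z),
\]
where $W$ consists of reduced $c$-words over $T$ of bounded degree, not all constant. In the case of $\LL$ we also claim that $W$ is cyclically reduced.

For a free or abelian floor, write $u$ in normal form with respect to $t$, cyclically reduced in the case of $\LL$, and replace $t$ by $tz$. For an abelian floor, the separators do not commute with the peg. For a free floor they are non-trivial, and we choose $c\in\F$ commuting with none of them. In the case of $\LL$ the element $g_lg_0$ is counted among the separators.

For a surface floor, fix once and for all a finite filling family of twisting curves on $\Sigma$. In the universal cover, any two distinct boundary lines are separated by a lift of one of these curves. The same holds for two distinct lifts of a base point if $\Sigma$ is closed. Also, every non-peripheral closed geodesic crosses one of the curves. Hence, for some curve $c$ of the family, an entry of $u$ moves the vertex fixed by $H_1$ in the $T$-tree dual to $c$. In the case of $\LL$, the element $u$ is hyperbolic in that tree. The distance moved is bounded, by the bound on the size.

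Write $u$ in normal form for this splitting, cyclically reduced in the case of $\LL$. Twisting inserts one letter $z^{\pm1}$ for each edge crossed. The separators lie outside $\subg{c}$ because the form is reduced. This proves the claim.

By Fact \ref{Test}(1), the words $h_n(W)$ remain reduced, or cyclically reduced, for $n$ large. By Fact \ref{Test}(3), given any $N$, there is such an $n$ for which $h_n(W)(z)$ satisfies $\phi(x,b)$ for more than $N$ powers $z$ of $h_n(c)$. Words of bounded degree form finitely many definable families. For $N$ large, Fact \ref{NFCP} therefore shows that $h_n(W)$ is a curve.
\end{proof}

\begin{corollary}\label{Curves}
An infinite set of real tuples, or an infinite subset of $\LL$, which is definable over a model $M$ contains a curve over $M$.
\end{corollary}

\begin{proof}
By Fact \ref{NFCP}, both (b) and the finiteness of $\phi(\F,b)$ are first order conditions on $b$.
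\end{proof}

Given a curve in $X$ over $M$ and a model $M'\supseteq M$, we can choose a parameter $z\in C(c)\setminus M$ that gives a point of $X$ and is independent from $M'$ over $M$. We call such a $z$ \textbf{general over $M'$}. It does not lie in $M'$.

Call a formula $\psi(x,y)$ \textbf{algebraic} if it has finitely many solutions $x$ for every $y$. Alternative (a) always holds for such a formula, which gives the next two statements.

\begin{corollary}\label{Lipschitz}
For every algebraic formula $\psi(x,y)$ in real variables there is $K$ such that $\F\models\psi(a,b)$ implies $|a|\leq K(|b|+1)$.
\end{corollary}

\begin{lemma}\label{Syllables}
Let $\psi(x;v,y)$ be algebraic, with $x$ a real variable or a variable of sort $\LL$. There is $K$, depending only on $\psi$, with the following property. Let $M\subseteq M'$ be models, $W$ a tuple of $c$-words over $M$, $b$ a tuple in $M'$, and $z\in C(c)$. Then every solution of $\psi(x;W(z),b)$ is represented by a product of at most $K$ elements of $\subg{M,C(c)}\cup M'$.
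\end{lemma}

\begin{proof}
Take $K$ from Proposition \ref{Alternative}. Keep the exponents of $W$ fixed, let $e$ list $c$ and the coefficients, and let $e$ and $b$ vary in $\F$.

For each $e$ there is a finite set $E$ such that, for all $z\in C(c)$, every subword of $W(z)$ is a product of at most $L$ elements of $E\cup C(c)$. Indeed, one can take the subwords of $e$ and of a generator of the centralizer, and then $L$ depends only on the number of coefficients. For each $b$, let $E'$ be its finite set of subwords. We obtain the following statement $\Theta(e,E,b,E')$: for all $z\in C(c)$, every solution $x$ of $\psi(x;W(z),b)$ is represented by a product of at most $K$ factors, each of which lies in $E'$ or is a product of at most $L$ elements of $E\cup C(c)$.

Each pair $(z,x)$ uses boundedly many elements of $E$ and $E'$. By the covering part of Fact \ref{NFCP} in the variables $(z,x)$, for each $(e,b)$ the statement holds with subsets of $E$ and $E'$ of bounded size. A second application, in the variable $b$, gives one subset of $E$ of bounded size that serves for all $b$. With these bounds,
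\[
\forall e\ \exists E\ \forall b\ \exists E'\ \ \Theta(e,E,b,E')
\]
is a first order sentence true in $\F$. For the given $e$ in $M$ and $b$ in $M'$, choose $E$ in $M$ and then $E'$ in $M'$.
\end{proof}

\section{Amalgams and algebraic closure}

In the next two lemmas, $M$ is a model and $H_1,H_2$ are small subgroups containing $M$. We assume that $H_1$ and $H_2$ are independent over $M$, and that $M$ is malnormal in $H_2$.

\begin{lemma}\label{Amalgam}
We have $\subg{H_1,H_2}=H_1*_MH_2$, and $H_1$ is malnormal in this group.
\end{lemma}

\begin{proof}
We prove by induction on $l\geq1$ that
\[
y_1u_1y_2u_2\cdots y_lu_l\neq1
\]
whenever $y_i\in H_2\setminus M$, the tuple $u$ is independent from $H_2$ over $M$, and $u_1,\dots,u_{l-1}\notin M$. Up to conjugation this covers all reduced words that involve $H_2$. The case $l=1$ follows from independence.

Suppose that such a product is trivial, with $l>1$. There is a finite set $E\subseteq M$ such that no product $y_iv_i\cdots v_{j-1}y_j$, with fewer than $l$ factors $y$ and with all $v_k\in M\setminus E$, lies in $M$. Otherwise compactness would give a shorter relation whose coefficients realize a type over $H_2$ that is finitely satisfiable in $M$, and whose inner coefficients lie outside $M$. This would contradict the induction hypothesis.

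Let $X$ be the set of tuples $v$ such that $v_1,\dots,v_{l-1}\notin E$, and $y'_1v_1\cdots y'_lv_l=1$ when $y'$ realizes the non-forking extension of $\tp(y/M)$ to $Mv$. This set is definable over $M$. It contains $u$, so it is infinite. Take a curve $v(z)$ in $X$ over $M$, made of $c$-words, and take $z$ general over a model $M'\supseteq H_2$. Then
\[
y_1v_1(z)\cdots y_lv_l(z)=1.
\]
Regard the left side as a $c$-word over $M'$. Between two consecutive non-constant $v_i(z)$ stands a product of the kind excluded from $M$ by the choice of $E$. The corresponding separator lies in $H_2\setminus M$, so it does not commute with $c\in M$. The word is therefore reduced and non-constant, contradicting Lemma \ref{Words}.

For malnormality, note that in the Bass--Serre tree no non-trivial element fixes two distinct edges at a vertex of type $H_2$.
\end{proof}

\begin{lemma}\label{Canonical}
Let $a\in\dcl^{eq}(H_1)$. Let $g=u_0y_1u_1\cdots y_lu_l$, where $u_i\in H_1$, $y_i\in H_2\setminus M$, and $u_1,\dots,u_{l-1}\notin M$. Assume one of the following:
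\begin{enumerate}
\item[(i)] $g\in\acl(H_2a)$;
\item[(ii)] $l\geq1$, $u_0=1$, $u_l\notin M$, and $[g]\in\acl^{eq}(H_2a)$.
\end{enumerate}
Then every $u_i$ lies in $\acl(Ma)$.
\end{lemma}

\begin{proof}
Write $g=P(u,y)$. Choose a model $M_1\supseteq H_1$ independent from $H_2$ over $M$, so that Lemma \ref{Amalgam} applies to $M_1$ and $H_2$. A \emph{block} of $P(v,y)$ is a subword $y_iv_i\cdots v_{j-1}y_j$. In case (ii) we require $v_0=1$ and read blocks cyclically, with at most $l$ factors $y$.

For a tuple $v$, let $y',y''$ be independent realizations of the non-forking extension of $\tp(y/M)$ to $M_1v$. Let $X$ be the set of $v$ such that:
\begin{itemize}
\item $P(v,y')=P(u,y')$ in case (i), or $[P(v,y')]=[P(u,y')]$ in case (ii);
\item every block takes different values at $(v,y')$ and at $(v,y'')$.
\end{itemize}
This set is definable over $M_1$.

We claim that $X$ contains every $v$ with the same type as $u$ over $\acl^{eq}(Ma)$. The second condition depends only on $\tp(v/M)$. It holds for $u$, since by Lemma \ref{Amalgam} no block of $P(u,y)$ lies in $M_1$. For the first condition, we may assume that $v$ is independent from $H_2$ over $M_1$. Then $u$ and $v$ are both independent from $H_2$ over $Ma$. By stationarity they have the same type over $\acl^{eq}(H_2a)$, which contains $y$ and also $g$ or $[g]$. The claim follows.

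It is now enough to show that $X$ is finite. If it is not, take a curve $v(z)$ in $X$ over $M_1$, made of $c$-words, and take $z$ general over a model $M'\supseteq M_1H_2$. A block standing between consecutive non-constant entries of $v(z)$ lies in $\subg{M_1,H_2}$. By the second condition it does not lie in $M_1$. Since $M_1$ is malnormal in $\subg{M_1,H_2}$, the corresponding separator does not commute with $c$.

So $P(v(z),y)$ is a non-constant reduced $c$-word over $M'$, and it is cyclically reduced in case (ii). But its value is $g\in M'$ in case (i), and its class is $[g]\in M'^{eq}$ in case (ii). This contradicts Lemma \ref{Words}.
\end{proof}

The next proposition is where rank one is used. A minimal type is a limit of curves, and the limit cannot fork because it is not algebraic.

\begin{proposition}\label{Separation}
Let $M$ be an $\aleph_1$-saturated model. Let $a$ be a real tuple or an element of $\LL$, with $\tp(a/M)$ minimal. Let $b\in\M^{eq}$ be independent from $a$ over $M$, with $\tp(b/M)$ orthogonal to centralizers. Let $d\in\acl^{eq}(Mab)$ be a real element or an element of $\LL$. Then there are models $N_1,N_2\supseteq N_0\supseteq M$ such that:
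\begin{enumerate}
\item $a\in N_1^{eq}$, $b\in N_2^{eq}$, and $N_0$ is independent from $ab$ over $M$;
\item $N_1$ and $N_2$ are independent over $N_0$, and $N_0$ is malnormal in $N_2$;
\item $d$ is represented by an element of $\subg{N_1,N_2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Fact \ref{Domination} to $b$. The resulting model $M'$ is independent over $M$ from every tuple in $C(c)$, for each $c\in M\setminus\{1\}$. So $M$ is malnormal in $M'$ by Lemma \ref{Malnormal}. Choose an algebraic formula $\psi$ and a tuple $m$ in $M'$ with $\psi(d;a,m)$. If $a\in\LL$, we read $\psi$ as a formula about a real representative of $a$. Let $K$ be given by Lemma \ref{Syllables}.

For each formula $\phi\in\tp(a/M)$, choose a curve in $\phi$ over $M$, made of $c_\phi$-words. Let $a_\phi$ be its value at a parameter $z_\phi$ general over $M'$. Then $a_\phi$ satisfies $\phi$ and does not lie in $M'^{eq}$. Each of the finitely many solutions of $\psi(x;a_\phi,m)$ is represented by a product of at most $K$ elements of $\subg{M,C(c_\phi)}\cup M'$.

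Only finitely many elements of $C(c_\phi)$ occur in these products. Together with $z_\phi$ they are independent from $M'$ over $M$. So they lie in a model $M_\phi\supseteq M$ independent from $M'$ over $M$.

Take an ultrafilter on $\tp(a/M)$ that contains, for each $\phi$, the set of formulas implying $\phi$. Form the ultraproduct of models containing $M_\phi M'$, with predicates for $M$, $M_\phi$ and $M'$, and embed it elementarily in $\M$ over $M'$. Let $N_0$, $N_1$ and $N_2$ be the interpretations of the three predicates, and let $a^*$ be the limit of the $a_\phi$.

Independence over a model is the same as finite satisfiability in it, so it is expressed by first order sentences in this language. So is malnormality. Hence (2) holds. Since $K$ does not depend on $\phi$, every solution of $\psi(x;a^*,m)$ is represented in $\subg{N_1,N_2}$.

Now $a^*$ realizes $\tp(a/M)$ and does not lie in $N_2^{eq}$. By minimality it is independent from $N_2$ over $M$. In particular $\tp(a^*/M')=\tp(a/M')$, and after an automorphism over $M'$ we may assume that $a^*=a$. This gives (3). Finally $\tp(N_0/M')$ is finitely satisfiable in $M$, so $N_0$ is independent from $aM'$ over $M$. This gives (1).
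\end{proof}

\begin{corollary}\label{Closure}
Let $M$ be an $\aleph_1$-saturated model. Let $a_1,\dots,a_n$ be real tuples, independent over $M$, whose types over $M$ are minimal and orthogonal to centralizers. Then
\[
\acl(Ma_1\dots a_n)=\acl(Ma_1)*_M\cdots*_M\acl(Ma_n).
\]
\end{corollary}

\begin{proof}
Put $a=a_1$ and $b=(a_2,\dots,a_n)$. By induction and Lemmas \ref{Malnormal} and \ref{Amalgam}, it suffices to show that each $d\in\acl(Mab)$ lies in $\subg{\acl(Ma),\acl(Mb)}$.

Take $N_0,N_1,N_2$ from Proposition \ref{Separation}, and write $d$ in reduced form in $N_1*_{N_0}N_2$. By Lemma \ref{Canonical}(i), its syllables from $N_1$ lie in $\acl(N_0a)$. The model $N_0$ is malnormal in $\acl(N_0a)$. So the same lemma applies with $(H_1,H_2)=(N_2,\acl(N_0a))$, and the remaining syllables lie in $\acl(N_0b)$.

Thus, for some tuple $e$ in $N_0$, the element $d$ is a word in solutions of algebraic formulas over $ea$ and over $eb$. This is a first order property of $(e,a,b,d)$. Since $\tp(e/Mabd)$ is finitely satisfiable in $M$, we can take $e$ in $M$.
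\end{proof}

\section{Proof of the main results}

Theorem \ref{Ranks} needs one more ingredient, whose proof we postpone to Section \ref{WordSec}.

\begin{proposition}\label{Word}
Let $\phi(x,y)$ be a formula with $x$ a single real variable. There is a word $w(x)$ with coefficients in $\F$ such that $w:\M\to\M$ is finite-to-one and every instance of $\phi(w(x),y)$ defines a finite or cofinite set.
\end{proposition}

\subsection{Proof of Theorem \ref{Dichotomy}}

Suppose that $p$ is minimal, orthogonal to centralizers, and not trivial. We shall reach a contradiction. The assertion about local modularity then follows from Lemma \ref{Centralizers}.

We are free to replace $p$ by a non-forking extension or by an interalgebraic type. By Lemma \ref{ReductionToL} we may take it in the sort $\LL$. Consider a minimal dependent set of at least three realizations, and add all but three of them to the base. Over a suitable $\aleph_1$-saturated model $M$ we obtain a \emph{triangle}: pairwise independent realizations $a,b,d$, each algebraic over $M$ and the other two.

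\medskip\noindent\emph{Step 1: we may take $p$ in the real sort.}
By Proposition \ref{Separation} and Lemma \ref{Amalgam}, we have $d=[g]$ with $g\in N_1*_{N_0}N_2$. If $g$ were conjugate into $N_1$, then $d$ would lie in $N_1^{eq}$ and in $\acl^{eq}(N_2a)$, hence in $\acl^{eq}(N_0a)$. This is impossible, since $a,b,d$ is still a triangle over $N_0$. Likewise $g$ is not conjugate into $N_2$.

After conjugating $g$ we can therefore apply Lemma \ref{Canonical}(ii). It gives a real element of $\acl(N_0a)\setminus N_0$, and this element is interalgebraic with $a$ over $N_0$.

\medskip\noindent\emph{Step 2: $p$ is locally modular.}
Let $a,b,d$ now be a real triangle over an $\aleph_1$-saturated model $M$. Put $A=\acl(Ma)$, $B=\acl(Mb)$ and $D=\acl(Md)$. Corollary \ref{Closure} gives
\[
A*_MB=A*_MD=B*_MD.
\]
Choose a finite tuple $b^+$ in $B$, containing $b$, such that $a\in\subg{b^+,D}$. We claim that $B=\dcl(Mb^+)$.

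Let $\sigma$ be an elementary permutation of $B$ fixing $Mb^+$. Since $B$ and $D$ are independent over the model $M$, it extends to an automorphism of $\M$ fixing $D$ pointwise. This automorphism fixes $a$, so it preserves both $A$ and $B$. It therefore sends a reduced form in $A*_MB$ of an element of $D$ to a reduced form of the same element.

If $y\in B\setminus M$ is a syllable of such a form, it follows that $\sigma(y)=eye'$ with $e,e'\in M$. As $y$ is algebraic over $Mb$, there is $k\geq1$ with
\[
y=\sigma^k(y)=e^kye'^k.
\]
Now $M$ is malnormal in $B$ and torsion-free, so $e=e'=1$.

Let $B'$ be the subgroup of $B$ fixed by $\sigma$. We have shown that $D\leq\subg{A,B'}$. Hence $B\leq\subg{A,D}\leq A*_MB'$, which forces $B'=B$. The claim follows.

Let $q=\tp(b^+/M)$. By the claim and Corollary \ref{Closure}, we have $\acl(Ms)=\dcl(Ms)$ for every tuple $s$ of independent realizations of $q$. So all the multiplicities in Fact \ref{Geometric}(2) are equal to one. Hence $q$ is locally modular, and so is $p$.

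\medskip\noindent\emph{Step 3: the contradiction.}
Let $(\Gamma,+)$ be the abelian group given by Fact \ref{Geometric}(3). After enlarging $M$, a generic element $\gamma$ of $\Gamma$ is interalgebraic over $M$ with a realization of $p$. Let $m$ be the number of conjugates of this realization over $M\gamma$.

Take independent generics $\gamma_1,\dots,\gamma_n$ with $n>m$. Their sum $\gamma$ is generic, so there is a real element $e\notin M$ with exactly $m$ conjugates over $M\gamma$. By Corollary \ref{Closure},
\[
e\in\acl(M\gamma_1)*_M\cdots*_M\acl(M\gamma_n),
\]
and the factor containing the first syllable of $e$ is well defined. Every permutation of the $\gamma_i$ extends to an automorphism that fixes $M\gamma$ and permutes the factors accordingly. So $e$ has at least $n$ conjugates over $M\gamma$, a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{OneBased}]
A type of finite Lascar rank is analysable in minimal types \cite[Section 2.5]{Pillay}. These are locally modular, hence one-based. A type analysable in one-based types is one-based \cite{Wagner}.

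An infinite set of ordinal Morley rank would contain a type of Morley rank one over some model. By Lemma \ref{Centralizers} this type is orthogonal to centralizers. Lemma \ref{ReductionToL} then gives an infinite subset of $\LL$ of Morley rank one. That subset contains a curve, and hence a finite-to-one image of an infinite definable subset of a centralizer. This contradicts Lemma \ref{Centralizers}.
\end{proof}

\subsection{Proof of Theorem \ref{Ranks}}

We use two kinds of injective word maps. Lee \cite{Lee} constructed, in any number of variables, a word $v$ with the following property: if two tuples generate non-cyclic subgroups of $\F$ and give $v$ the same value, then they are simultaneously conjugate. Hence
\[
\pi(x_1,\dots,x_k)=v(x_1,\dots,x_k,f_1,f_2)
\]
is injective. We write $\pi$ for this map in every arity. For $m\geq1$ put
\[
\lambda_m(x)=\pi\big((xf_1)^m,(xf_1^{-1})^m,(xf_2)^m,(xf_2^{-1})^m\big).
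\]
This map is injective too. For $x\in\F$, one of the four elements $xf_i^{\pm1}$ is cyclically reduced and longer than $x$. Corollary \ref{Lipschitz}, applied to the inverse of $\pi$, gives $K_0$ independent of $m$ such that
\begin{equation}\label{Stretch}
m|x|\leq K_0(|\lambda_m(x)|+1).
\end{equation}

Write $\alpha$ as an increasing union of finite sets $I_n$ with $I_0=\{0\}$. We use variables $x^n_i$, for $n<\omega$ and $i\in I_n$, and call $n$ the level and $i$ the index. Let $\Sigma$ be the system of equations
\[
x^n_i=w^n_i\circ\lambda_{m(n,i)}\circ\pi\big((x^{n+1}_j)_{j\in I_{n+1},\,j\geq i}\big),
\]
where the finite-to-one words $w^n_i$ and the integers $m(n,i)$ are chosen below.

In a solution of $\Sigma$, the element $x^n_i$ is interalgebraic with $(x^{n+1}_j)_{j\geq i}$. It follows that $A_i=\acl(x^n_i)$ does not depend on $n$, and that $A_j\subseteq A_i$ for $i<j$.

List all formulas in these variables and in parameter variables $y$ as $(\theta_n)_{n<\omega}$, so that $\theta_n$ involves only levels at most $n$. At stage $n$, the earlier equations turn $\theta_n$ into a formula $\phi_1(x^n_{i_1},\dots,x^n_{i_s},y)$, where $I_n=\{i_1<\dots<i_s\}$. For $k=1,\dots,s$, choose $w^n_{i_k}$ by applying Proposition \ref{Word} to $\phi_k$ in its first variable, and put
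\[
\phi_{k+1}(x^n_{i_{k+1}},\dots,x^n_{i_s},y):=\exists^\infty v\ \phi_k\big(w^n_{i_k}(v),x^n_{i_{k+1}},\dots,x^n_{i_s},y\big).
\]

Next choose the integers $m(n,i)$, in decreasing order of $i$, so that for some constant $L_n$ every solution in $\F$ of the equations of stages $0,\dots,n$ satisfies
\begin{equation}\label{Ratio}
|x^l_i|\geq n\,|x^l_j|-L_n\qquad(l\leq n,\ \ i<j\text{ in }I_l).
\end{equation}
To see that this is possible, let $\ell$ be the length of the tuple $(x^{n+1}_k)_{k\geq i}$. The element $x^l_j$ is a word in this tuple that does not involve $m(n,i)$, so $|x^l_j|\leq K_1(\ell+1)$. On the other hand, $x^n_i$ is algebraic over $x^l_i$ by a formula from the earlier stages. Apply Corollary \ref{Lipschitz} to that formula and to the inverses of $w^n_i$ and $\pi$. With (\ref{Stretch}) this bounds $m(n,i)\,\ell$ by $K_2|x^l_i|$ plus a constant. Neither $K_1$ nor $K_2$ depends on $m(n,i)$, so any large value will do.

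\begin{lemma}\label{Strict}
Let $x$ be a solution of $\Sigma$ in $\M$, let $M$ be a model, and let $i<j$. If $A_j\not\subseteq M$, then $A_i\not\subseteq\acl(MA_j)$.
\end{lemma}

\begin{proof}
Otherwise $\psi(x^l_i;x^l_j,b)$ holds for some $l$, some algebraic formula $\psi$ and some $b$ in $M$. Let $K$ be the constant of Corollary \ref{Lipschitz} for $\psi$, and take $n>\max(K,l)$. In $\F$, for each value of the parameter $b$, the formula $\psi$ and (\ref{Ratio}) bound $|x^l_j|$. So $\psi$ and the equations of stages $0,\dots,n$ leave finitely many values for $x^l_j$. By Fact \ref{NFCP} the same is true in $\M$. Hence $x^l_j\in M$, and $A_j\subseteq M$.
\end{proof}

Let $\beta(x/M)$ be the least $i$ with $A_i\subseteq M$, or $\alpha$ if there is none.

\begin{lemma}\label{Unique}
For solutions $x$ of $\Sigma$, the type $\tp(x/M)$ is determined by $\beta=\beta(x/M)$ and the values of the entries of index at least $\beta$.
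\end{lemma}

\begin{proof}
Consider $\theta_n$ with parameters in $M$, and suppose that $i_k<\beta$. Then $x^n_{i_k}$ is not algebraic over $M$ and $x^n_{i_{k+1}},\dots,x^n_{i_s}$. This is clear if those elements lie in $M$, and otherwise it is Lemma \ref{Strict}. So $x^n_{i_k}=w^n_{i_k}(v)$ with $v$ not algebraic over the same set. By the choice of $w^n_{i_k}$, the formulas $\phi_k$ and $\phi_{k+1}$ have the same truth value at $x$. Repeating this eliminates all the variables of index less than $\beta$.
\end{proof}

We now show by induction on $\beta=\beta(x/M)$ that $U(x/M)=\beta$. Let $M'\supseteq M$ be a model. A non-forking extension does not change $\beta$. By Lemma \ref{Unique} it is the only extension to $M'$ with this property. So $\tp(x/M')$ forks over $M$ exactly when $\beta(x/M')<\beta$.

Every value $\gamma<\beta$ occurs. Indeed, take $M'\supseteq MA_\gamma$ independent from $x$ over $MA_\gamma$. Then $\beta(x/M')=\gamma$ by Lemma \ref{Strict}. This completes the induction.

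If all entries of level $n$ are chosen outside a model $M$, the equations give entries outside $M$ at all lower levels. By compactness, $\Sigma$ has a solution $x$ with $\beta(x/\F)=\alpha$. Put $p_\alpha=\tp(x^0_0/\F)$. The whole of $x$ is algebraic over $x^0_0$, so $U(p_\alpha)=\alpha$.

Let $\phi$ belong to the non-forking extension of $p_\alpha$ to a model $M$. By Lemma \ref{Unique} and compactness, there is $n$ such that $\phi(x^0_0)$ holds whenever the entries of level $n$ lie outside $M$ and the lower levels are computed from them. Give all entries of level $n$ the same value $t\notin M$. Then $x^0_0$ is a word in $t$ and is interalgebraic with $t$.

If $t$ is generic in $\M$ over $M$, it has Lascar rank $\infty$, because $\M$ is not superstable. So $\phi$ has Shelah rank $\infty$. If $M=\F$ and $t$ is a new basis element, we obtain a solution in $(\F*\Z)\setminus\F$.

Finally, if $p_1$ were non-orthogonal to a centralizer, a non-forking extension of it would contain a formula of Shelah rank one. We have just excluded this, so $p_1$ is trivial by Theorem \ref{Dichotomy}. \qed

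\section{Finding a word}\label{WordSec}

It remains to prove Proposition \ref{Word}.

\subsection{Generic sets and pieces}

A definable subset of a group is \textbf{generic} if finitely many of its translates cover the group. The free group is connected \cite{Poizat}, so $\M^r$ has a unique generic type, realized by $r$ independent generic elements. By stability, for every definable family of non-generic sets there is $k$ such that each member contains fewer than $k$ terms of any sequence of independent generics.

A \textbf{piece} of a tuple of reduced words is a non-empty word that occurs in the tuple in two different ways. The two occurrences may overlap, and one may be inverted.

\begin{fact}[Kharlampovich--Myasnikov]\label{Pieces}
If $Z\subseteq\F^r$ is definable and not generic, there is $K$ such that every tuple in $Z$ has an entry that is a concatenation of at most $K$ letters and pieces of the tuple.
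\end{fact}

The main theorem of \cite{KM13} gives this conclusion for $Z$ or for its complement. The complement is generic, so it contains tuples of long words with arbitrarily strong small cancellation. The conclusion therefore holds for $Z$.

\subsection{The choice of the word}

Consider the definable family consisting of the singletons and, for each instance of $\phi$, whichever of that instance and its complement is not generic. It suffices to find $w$ such that $w^{-1}(Y)$ is finite for every member $Y$ of the family. By Fact \ref{NFCP} we may check this in $\F$.

For $r$ large, the set $Z$ of $r$-tuples whose entries lie in a common member of the family is not generic. Fix such an $r$, and take $K$ from Fact \ref{Pieces}.

Now consider the following conditions on an element $e$ and on a pair $(e,e')$, with parameters $c\neq1$ and $a_1,\dots,a_4$:
\begin{align}
e&\in a_1C(c)a_2C(c)a_3,\label{Single}\\
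e'&\in a_1C(c)a_2e^{\pm1}a_3C(c)a_4.\label{Pair}
\end{align}
In $\F$ the sets (\ref{Single}) have at most quadratic growth, so they are not generic. The sets (\ref{Pair}) have fibres of that form, so they are not generic either. Hence there is $k$ such that, in a sequence of independent generics, fewer than $k$ terms satisfy any one instance of (\ref{Single}), and fewer than $k$ disjoint pairs of distinct terms satisfy any one instance of (\ref{Pair}).

Fix $N>10k^3+8k^2K+4(K+1)$. Since $\F\prec\M$, there are $e_1,\dots,e_N\in\F$ with the two properties just stated. We put
\[
w(x)=xe_1xe_2\cdots xe_Nx.
\]

\subsection{Proof of Proposition \ref{Word}}

Suppose that $w^{-1}(Y)$ is infinite. By Corollary \ref{Curves} it contains a curve over $\F$, given by a $c$-word $W(z)=g_0z^{k_1}\cdots z^{k_l}g_l$. The separators of the $c$-word $w(W(z))$ form a list of $N+1$ copies of $g_1,\dots,g_{l-1}$, with the \textbf{junctions} $s_j=g_le_jg_0$ between them.

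Give each separator $s$ the label $C(c)sC(c)$. Two intervals of the list \textbf{match} if they are distinct and carry the same sequence of labels, or if one carries the inverses of the labels of the other in reverse order.

\begin{lemma}\label{Match}
An interval that matches some interval contains fewer than $3k$ junctions.
\end{lemma}

\begin{proof}
The junctions occupy the positions divisible by $l$, and a match acts on positions by a translation or a reflection. So there are two cases. In the first, all the junctions of the interval are matched with copies of a single $g_i$. The corresponding $e_j$ then satisfy one instance of (\ref{Single}), so there are fewer than $k$ of them.

In the second case junctions are matched with junctions, and at most one is matched with itself. The corresponding pairs satisfy one instance of (\ref{Pair}). From $3k$ junctions we would obtain $k$ disjoint pairs of distinct terms, which is impossible.
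\end{proof}

We next reduce $w(W(z))$. By (\ref{Single}), fewer than $k$ junctions commute with $c$. So this word is a product of at most $k$ reduced $c$-words, which we multiply from left to right.

One multiplication cancels a final segment of the separators on the left against an initial segment on the right, and these segments carry inverse labels in reverse order. It absorbs at most three further separators and creates at most one new one. The segment on the left consists of at most $k$ intervals of the original list and at most $k$ new separators. By Lemma \ref{Match}, the multiplication destroys at most $6k^2+k+3\leq10k^2$ junctions.

We end with a reduced $c$-word $V$. Its separators form at most $k$ intervals of the original list, together with at most $k$ new separators. At least $N-10k^3$ of them are junctions.

Let $d$ generate the centralizer of $c$ in $\F$. Choose $n_1,\dots,n_r$ such that each $x_i=V(d^{n_i})$ lies in $Y$, and such that $|n_1|$ and all the ratios $|n_{i+1}/n_i|$ are very large. Then $(x_1,\dots,x_r)\in Z$. So some $x_i$ is a concatenation of at most $K$ letters and pieces.

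As in Lemma \ref{Words}, the word $x_i$ is a sequence of long runs, and each separator of $V$ corresponds to two consecutive runs. The label of the separator records the relative position of the two translates of the axis of $d$, so it can be read from the word. Say that one of our pieces \emph{covers} a separator if both adjacent runs lie in its interior. Each of the at most $K+1$ endpoints in the concatenation prevents at most four separators from being covered.

Suppose that a piece covers a separator. It then contains a whole maximal run of length comparable to $|n_i|$. No $x_j$ with $j\neq i$ has such a run, so the second occurrence of the piece is also in $x_i$. The separators covered by the two occurrences have the same labels in different positions, or inverse labels in reverse order.

Cutting at the ends of the original intervals on both sides, we divide the covered separators into at most $2k$ matched intervals and at most $2k$ other separators. By Lemma \ref{Match}, the piece covers at most $8k^2$ junctions. Counting the junctions of $V$ now gives
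\[
N-10k^3\leq8k^2K+4(K+1),
\]
contrary to the choice of $N$. \qed

\end{document}
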